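\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\KK}{\mathbf K}
\newcommand{\ST}{\mathbf S}
\newcommand{\UU}{\mathbf U}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\title{Dominating Cycles in Cubic Graphs\\ of High Cyclic Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf keywords: } dominating cycle, hamiltonian cycle, cubic, cyclic connectivity, line graph, local lemma

\begin{abstract}
Tutte suggested in 1971 that 3-connected bipartite cubic graphs are hamiltonian. This is false, and Brinkmann, Goedgebeur and McKay, who found cyclically 5-connected counterexamples, asked how much higher the cyclic connectivity can be. A conjecture of Thomassen predicts that every cubic graph of sufficiently high cyclic connectivity is hamiltonian, whether bipartite or not.

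We prove that this is true up to a small independent set. For every $\eps>0$ there is a $k$ such that every cyclically $k$-connected cubic graph on $n$ vertices has a cycle which misses at most $\eps n$ vertices, no two of them adjacent. In particular, the Dominating Cycle Conjecture holds for all cubic graphs whose cyclic connectivity exceeds an absolute constant, and these graphs have hamiltonian line graphs.
\end{abstract}

\section{Introduction}

Our graphs are finite, and they are simple except when they arise by contraction. For undefined terms see~\cite{Diestel}.

Many attempts have been made to derive hamiltonicity of cubic graphs from connectivity. Tutte refuted Tait's conjecture about planar 3-connected cubic graphs in 1946, and Horton refuted Tutte's own suggestion about bipartite 3-connected cubic graphs in 1976. Ellingham and Horton then found a cyclically 4-connected bipartite counterexample, and Georges and Kelmans found one on 50 vertices. Brinkmann, Goedgebeur and McKay~\cite{BGM}, whose article describes this history, proved that 50 is the minimum order. They also constructed cyclically 5-connected counterexamples and asked whether one can go higher. Barnette's conjecture, which assumes both planarity and bipartiteness, has recently been proved~\cite{OpenAI}.

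A cubic graph on at least 8 vertices is \emph{cyclically $k$-connected} if no set of fewer than $k$ edges separates two cycles. Such a graph has girth at least~$k$, and each of its cuts with fewer than $k$ edges has a side with fewer than $k$ vertices. A conjecture attributed to Thomassen says that for some $k$ all these graphs are hamiltonian.

A cycle is \emph{dominating} if the vertices that it misses form an independent set. The Dominating Cycle Conjecture, which goes back to Ash and Jackson~\cite{AJ} and Fleischner~\cite{Fl}, says that every cyclically 4-connected cubic graph has a dominating cycle. It is equivalent to Thomassen's conjecture that 4-connected line graphs are hamiltonian~\cite{FJ}, to the Matthews--Sumner conjecture, and to many other statements~\cite{BRV}. For line graphs a stronger connectivity assumption is known to suffice: Kaiser and Vr\'ana~\cite{KV} proved that 5-connected line graphs of minimum degree at least~6 are hamiltonian. This does not help for cubic graphs, whose line graphs are 4-regular. Indeed, Maz\'ak~\cite{Mazak} recently noted that the literature contains no linear lower bound on the circumference of cubic graphs of any fixed cyclic connectivity. The bound for 3-connected cubic graphs is $\Omega(n^{0.8})$~\cite{LYZ}.

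We prove the following.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a $k$ such that every cyclically $k$-connected cubic graph on $n$ vertices has a dominating cycle of length at least $(1-\eps)n$.
\end{theorem}

A graph with a dominating cycle has a hamiltonian line graph~\cite{HNW}.

\begin{corollary}
There is a $k$ such that the line graph of every cyclically $k$-connected cubic graph is hamiltonian.
\end{corollary}

Theorem~\ref{thm:main} falls short of Thomassen's conjecture on cubic graphs, which we do not settle even in the bipartite case. Our $k$ is enormous, and we do not compute it.

The natural plan is to take a 2-factor and merge its cycles by small exchanges. When the girth is large there are no small exchanges. We can construct \emph{switches} that merge two cycles, but their size is a power of $\log n$, so there is room for only $o(n)$ of them, while a 2-factor might have $n/k$ cycles.

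We therefore place the switches first, and then look for disjoint cycles which together dominate the graph and each of which passes through a switch. Since independent vertices may be missed, the degree conditions become parity conditions. We decide the edges in rounds, and each round leaves a sparser network undecided, in which the cycles that can still be closed are longer. A part of the network can be completed as soon as this length is large compared with the spacing of the switches.

Section~\ref{sect:tools} collects general tools. Section~\ref{sect:networks} constructs sparse, well-connected subgraphs. Section~\ref{sect:solve} carries out the rounds. In Section~\ref{sect:proof} we build the switches and prove Theorem~\ref{thm:main}.

\section{Tools}\label{sect:tools}

We write $\delta_H(T)$ for the number of edges of $H$ leaving the vertex set~$T$. Logarithms are to base~2, norms are Euclidean, and we ignore roundings that do not matter. The letters $c$ and $C$ denote positive absolute constants which may change from line to line, and $C_D$ is such a constant that depends on a parameter~$D$.

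Consider finitely many events determined by independent random variables. Call two events \emph{related} if they depend on a common variable, unless for each common variable there is a value which both events require. We use the lopsided local lemma~\cite{ES} in the following form.

\begin{lemma}\label{lem:lll}
Suppose that each event $A$ has a number $w(A)$ such that $x(A)=e^{w(A)}\Pr(A)\le 1/2$, and the sum of $x(B)$ over the events $B$ related to $A$ is at most $w(A)/2$. Then with positive probability none of the events occurs.
\end{lemma}

\begin{lemma}[Aharoni and Berger~\cite{AB}]\label{lem:base}
Suppose that a matroid has $t$ disjoint bases, and that each element is in conflict with at most $t/2$ others. Then some base contains no conflicting pair.
\end{lemma}

Indeed, let $E$ be the union of the $t$ bases. By~\cite{AB}, a simplicial complex contains a base if its restriction to each $S\subseteq E$ has topological connectivity $\eta\ge r(E)-r(E\setminus S)$. The right side is at most $|S|/t$, and the conflict-free subsets of $S$ form a complex with $\eta\ge|S|/t$~\cite{Me}.

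We apply Lemma~\ref{lem:base} to three kinds of matroids and their direct sums. For partition matroids it is Haxell's theorem on independent transversals~\cite{Ha}. For graphic matroids we use that a $2t$-edge-connected graph has $t$ disjoint spanning trees. For the generic $K$-dimensional rigidity matroid we use that a $10tK(K+1)$-connected simple graph has $t$ disjoint bases, and that each of its bases is a $K$-connected spanning subgraph~\cite{GJKV}.

\begin{lemma}[West and Wu~\cite{WW}]\label{lem:ww}
If every cut separating a vertex set $T$ has at least $10$ edges, then there are edge-disjoint paths with ends in $T$ and no inner vertices in $T$ which, viewed as edges, form a connected graph on~$T$.
\end{lemma}

\begin{lemma}\label{lem:heat}
Let $\KK$ be a symmetric stochastic matrix such that $\|\KK f\|\le(1-\gamma)\|f\|$ for every $f\ge0$ with at most $V$ non-zero entries. In a product of $t$ copies of $\KK$ and any partial permutation matrices, every entry is at most $(1-\gamma)^t+1/(\gamma\sqrt V)$.
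\end{lemma}

\begin{proof}
If $f\ge0$ has sum at most~1, then $(f-1/V)_+$ has at most $V$ non-zero entries and $\min(f,1/V)$ has norm at most $1/\sqrt V$. So $\|\KK f\|\le(1-\gamma)\|f\|+1/\sqrt V$, and we iterate.
\end{proof}

The \emph{lazy walk} on a subcubic graph moves along each incident edge with probability $1/6$ and otherwise stays put. If all subsets $T$ of the support of $f$ satisfy $\delta(T)\ge h|T|$, then by Cheeger's inequality its matrix satisfies $\|\KK f\|\le(1-h^2/100)\|f\|$.

The next lemma is a variant of the expander extraction of Koml\'os and Szemer\'edi~\cite{KS}.

\begin{lemma}\label{lem:extract}
Let $\eps\le 1/10$. In a cubic graph, every non-empty set $T$ with $\delta(T)\le\eps|T|/2$ has a non-empty subset $S$ with $\delta(S)\le\eps|S|$ that induces a graph with the following properties. Its minimum degree is at least~$2$, it has no path of three vertices of degree~$2$, and each of its cuts whose smaller side has $t$ vertices has at least $\eps t/(2(3+\log t)^2)$ edges.
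\end{lemma}

\begin{proof}
Let $\psi(t)=t/2+t/(2+\log t)$, and take a minimal non-empty $S\subseteq T$ with $\delta(S)\le\eps\psi(|S|)$. Deleting a vertex of degree at most~1, or a path of three vertices of degree~2, would lower the left side by at least~1 and the right side by at most~$3\eps$. A cut with $m$ edges satisfies $2m>\eps(\psi(t)+\psi(|S|-t)-\psi(|S|))\ge\eps t/(3+\log t)^2$.
\end{proof}

Let $Y$ be a subgraph of a subcubic graph $H$ that meets every component. A breadth-first search from $Y$ partitions $V(H)$ into trees, called \emph{cells}, each rooted at one vertex of~$Y$. An edge between two cells, together with the tree paths to their roots, is a \emph{tie}. For a vertex set $T$, let $T^+$ be the union of the cells whose roots lie in~$T$. We show that a few random ties make the cuts of $Y$ reflect those of~$H$. For a related use of the local lemma see~\cite{BFK}.

\begin{lemma}\label{lem:ties}
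Let $p>0$ be sufficiently small, and let all cells have at most $1/p$ vertices. Suppose that some ties are \emph{unavailable}, and that some sets $\Phi$ of at most $1/p$ ties are \emph{forbidden}, where the sum of $p^{|\Phi|}$ over the forbidden sets containing any given tie is at most $p/1000$. Call an integer $b\ge p^{-10}$ \emph{admissible} if
\begin{itemize}\itemsep=0pt
\item each component of $Y$ has at least $b$ vertices or is the only one in its component of $H$, and
\item no connected set of at most $4b$ vertices of $Y$ meets more than $\sqrt b/2$ unavailable ties.
\end{itemize}
Then we can add to $Y$ a set of available ties containing no forbidden set, so that the resulting graph $Y'$ satisfies
\begin{equation}\label{eq:ties}
 \delta_H(T^+)\le |T|/\sqrt b+b^2\delta_{Y'}(T)
\end{equation}
for all $T\subseteq V(Y')$ and all admissible~$b$. Given disjoint sets of at least $p^{-10}$ available ties each, we can also ensure that at least a fraction $p/2$ of each set is added.
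\end{lemma}

\begin{proof}
Choose the available ties independently with probability~$p$. For each admissible $b$, partition $Y$ into connected \emph{blocks} of between $b$ and $4b$ vertices, a smaller component being a single block. A block meets at most $12b/p$ ties. Consider a set of $j$ blocks which is connected by ties and which at least $j\sqrt b$ ties leave. At least half of these ties are available, say $m$ of them. The event that fewer than $pm/2$ are chosen has probability at most $e^{-pm/8}$, and we give it $w=pm/16$. The given sets of ties are treated in the same way. The events of this kind that involve a fixed tie have total $x$ at most
\[
 e^{-p^{-9}/16}+\sum_{b\ge p^{-10}}\sum_{j\ge1}2(40b/p)^je^{-pj\sqrt b/32}\le p/100 .
\]
The event that a forbidden set is chosen gets $w=1$. Lemma~\ref{lem:lll} now applies.

Given $T$, let $\delta=\delta_{Y'}(T)$ and let $T_b$ be the union of the blocks contained in~$T$. At most $\delta$ blocks are split by~$T$, so $\delta_H(T^+)\le\delta_H(T_b^+)+12b\delta/p$. A chosen tie leaving $T_b$ either ends in a split block or contains an edge leaving~$T$, and an edge lies on at most $3/p$ ties. So there are at most $15b\delta/p$ such ties. Summing over the connected parts of $T_b$ gives $\delta_H(T_b^+)\le|T|/\sqrt b+60b\delta/p^2$, and~\eqref{eq:ties} follows.
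\end{proof}

\section{Frames and sparse networks}\label{sect:networks}

A \emph{frame} is a cubic graph $W$, not necessarily connected, with the following extra structure. Its vertices are called \emph{junctions} and its edges \emph{threads}. Each thread is subdivided by at least one \emph{pin}. Some pins are matched in pairs by new edges called \emph{strands}. The other pins are \emph{marks}, and a thread containing one is \emph{marked}. In the application, the threads are the undecided part of a graph, the strands are paths already selected for the cycle, and the marks are ends of selected paths that lead to switches.

We identify subgraphs of $W$ with their subdivisions. The vertices of degree~3 in a subgraph are its \emph{branch vertices}. Paths and cycles may use strands unless they are said to be \emph{in $W$}. The \emph{length} of a cycle is the number of its strands and junctions. The length of a non-trivial path is one more than the number of its strands and inner junctions. Girth and distance in a frame refer to this length. In the present section we also allow a cubic graph with no pins or strands, where these notions have their usual meaning.

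A subgraph $Y$ of $W$ is \emph{$d$-convex} if it contains every path of length at most $d$ with both ends in~$Y$. A directed thread $e$ \emph{points away} from such a $Y$ if no path of length at most $d/2$ sets out along $e$ and ends in~$Y$. A thread that leaves $Y$ points away from it, and so do at least two of the threads at each junction outside~$Y$. A path \emph{keeps $d$ clear} of $Y$ if every path of length at most $d$ from it to $Y$ goes through its first vertex.

\begin{itemize}
\item[$(*)$] Let $Y$ be $d$-convex, with $d$ large, let $e$ point away from $Y$, and let the girth exceed $2(t+d)$. A uniformly random path of $t$ threads in $W$ beginning with $e$ keeps $d/3$ clear of $Y$ with probability at least $1-t2^{-d/7}$.
\end{itemize}
This holds because at each of the $d/7$ junctions before the first violation, the path has to take the one thread that does not point away from~$Y$.

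Let $D$ be large, $\ell=D^6$ and $R=D^7$. A \emph{head} from $e$ is a path of $R-\ell$ threads in $W$ beginning with~$e$.

\begin{lemma}\label{lem:bush}
Let $W$ have girth at least $D^{10}$ and at most $2^D$ pins per thread. Let $Y_0$ be a $D^8$-convex subgraph, possibly empty, with no path of three branch vertices. There are subgraphs $B_1,B_2,B_3$ of minimum degree at least~$2$, disjoint from each other and from $Y_0$, with the following properties, where $Y=Y_0\cup B_1\cup B_2\cup B_3$.
\begin{itemize}\itemsep=0pt
\item[(a)] $Y$ is $D$-convex. The branch vertices of $B_i$ are more than $D$ apart, and every path of $3R$ threads in $B_i$ contains one.
\item[(b)] For all $e$ and $i$, at least a quarter of the heads from $e$ can be continued by a path of $\ell$ threads that ends in $B_i$, more than $D$ from its branch vertices, and that read backwards keeps $D$ clear of~$Y$.
\item[(c)] Suppose that the girth is at least $D^{2001}$, and that some directed threads have a \emph{prescribed continuation} of at most $D^{2000}$ threads. We can ensure that, for each $e$, at most a tenth of the heads from $e$ end in a thread whose prescribed continuation comes within distance $D$ of $B_1\cup B_2\cup B_3$.
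\end{itemize}
\end{lemma}

\begin{proof}
Put $E=D^3$ and $\Lambda=D^4$. A ball of radius $t$ contains at most $2^{CDt}$ junctions. For each $e$, partition the heads from $e$ into \emph{groups} of $2^D$ heads that differ pairwise within their first $D+1$ threads. The continuations of different heads of a group are more than $3R/2$ apart. A head that ends within $3\ell$ of $Y_0$ must move towards or inside $Y_0$ for all but its last $3\ell$ threads. So these heads form a fraction $o(1)$ as $D\to\infty$.

\step{Step 1: stems.}
Each pair consisting of a colour $i\in\{1,2,3\}$ and a path of $\Lambda$ threads more than $3E$ from $Y_0$ becomes a \emph{stem} independently with probability~$q$. An \emph{$i$-tail} of a head is a continuation by $\ell$ threads that ends in the middle third of a stem of colour~$i$, meets that stem only there, and is more than $E$ from $Y_0$ and from all other stems. Choose $q$ so that, without the last condition, a head ending more than $3\ell$ from $Y_0$ has on average one $i$-tail. The expected number of stems through a junction is then at most $C2^{-\ell}$. So such a head has an $i$-tail with probability at least $1-1/e-o(1)>1/2$, independently within a group. We exclude the following events.
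\begin{itemize}\itemsep=0pt
\item[(1)] Two given stems within distance $3E$ of each other are both chosen.
\item[(2)] In a given group, the number of heads with an $i$-tail is more than $2^D/100$ below its mean, or more than $2^D/100$ prescribed continuations come within $E$ of a stem.
\item[(3)] For given $e$ and $u\in[R/2,R]$, among the paths of $u$ threads beginning with $e$, more than $C2^{u-\ell}$ end on a stem, or more than $C2^{u-\ell}/\Lambda$ end at an end of a stem.
\end{itemize}
A stem contributes at most~2 to the counts in~(3). By Chernoff's bound, events (2) and (3) have probability at most $e^{-\mu}$, with $\mu=c2^D$ and $\mu=c2^{u-\ell}/\Lambda$ respectively. Give them $w=\mu/2$, and give events~(1) $w=1$. Each event is related to at most $2^{D^C}$ events (2) and~(3), whose contribution is negligible. The events~(1) related to a given event have total probability at most $2^{-\ell/2}$ times the expected number of chosen stems among its variables, and this is $o(w)$. So Lemma~\ref{lem:lll} applies. Fix the stems, and one $i$-tail for each directed thread at which a head with an $i$-tail ends.

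\step{Step 2: connections.}
At each end of a stem of colour $i$ fix a thread $e$ that continues it. By $(*)$, at least a third of the heads from $e$ have an $i$-tail and keep $E$ clear of $Y_0$ and the stems. Choose one of them uniformly, independently for each end, and call it together with its tail a \emph{connection}. Each possible connection has probability at most $C2^{\ell-R}$.

By~(3), the expected number of connections ending at a given junction is at most $C/\Lambda$. Let $v$ be a junction at distance at least $E/2$ from the stems. It cuts a connection through it into paths of $u\ge R/2$ and $R-u$ threads, both leading to stems. There are at most $C2^{u-\ell}$ choices for the first path. There are at most $C2^{R-u-E/2}$ for the second, since its last $E/2$ threads are determined by the others. So the expected number of connections through $v$ is at most $CR2^{-E/2}$.

Now let $\pi$ be a fixed connection, a tail, or a prescribed continuation more than $E$ from the stems. If another connection comes within $D$ of $\pi$, then either it does so at distance at least $E/2$ from the stems, or both end on the same stem within $D$ of each other. The expected number of such connections is at most
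\[
 D^{2000}\,2^{CD^2}R\,2^{-E/2}+CD/\Lambda=o(1).
\]
We exclude the event that the connections of two given ends come within $D$ of each other, with $w=2$. Let $j=2^D/100$. For any $j$ tails or surviving prescribed continuations of distinct heads in one group, and any assignment of distinct ends to them, we exclude the event that each assigned connection comes within $D$ of its path, with $w=j$. The latter events of one group have total $x$ at most $C^{2^D}o(1)^j$, and each end is involved with at most $2^{D^C}$ groups. So the events involving one end have total $x$ equal to $o(1)$, and Lemma~\ref{lem:lll} applies.

Let $B_i$ consist of the stems and connections of colour~$i$. Then (a) holds. A connection comes within $D$ of the continuations of at most one head of a group, so (b) and (c) hold too.
\end{proof}

We use (b) as follows. Let $Y'\supseteq B_i$ be $d$-convex, where $D/1000\le d\le D$. Let $e$ point away from~$Y'$, and suppose that at most $D^{100}$ junctions of $Y'$ within $2R$ of $e$ lie outside~$Y$. By $(*)$, some head in (b) keeps $d/3$ clear of $Y'$ and ends more than $2\ell$ from these junctions. We call it, together with its continuation, a \emph{link} from $e$ to~$B_i$. If $e$ starts in $Y'$, then the union of $Y'$ and the link is $d/3$-convex.

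\begin{lemma}\label{lem:networks}
For each large $D$ there is a function $\eps\mapsto\eps^*>0$ with the following property. For all $\eps_0>0$ and $K$ there is an $M$ such that, for all large $k$, every cyclically $k$-connected cubic graph $G$ has disjoint subgraphs $P,X_1,X_2,X_3$ of minimum degree at least $2$ as follows.
\begin{itemize}\itemsep=0pt
\item[(a)] Their union is $D/6$-convex, and its branch vertices are more than $D/6$ apart.
\item[(b)] $P$ is a graph $B_1$ given by Lemma~\ref{lem:bush} with $D^{20}$ in place of~$D$. Each $X_i$ arises from the graph $B_i$ given by Lemma~\ref{lem:bush} for some $Y_0\supseteq P$, by adding paths of length less than $3R$ between its vertices. All the added paths are at least $10R$ apart.
\item[(c)] $X_i$ is connected, and each of its cuts with fewer than $K$ edges has a side with at most $M$ vertices.
\item[(d)] If $\eps\ge\eps_0$, $T\subseteq V(X_i)$ and $\delta_{X_i}(T)\le\eps^*|T|$, then there is $U\subseteq V(G)$ with $U\cap V(X_i)=T$ and $\delta_G(U)\le\eps|T|$.
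\end{itemize}
\end{lemma}

\begin{proof}
\textit{Claim: } Let the $B_i$ be as in Lemma~\ref{lem:bush}, and let $B_i\subseteq H_i\subseteq G$, with every vertex of $H_i$ within distance $R$ of $B_i$ in~$H_i$. For all $K$ and $b_1$ there are $K'$ and $M$ such that the following holds. If each cut of $H_i$ with fewer than $K'$ edges has a side of bounded size, and $k$ is large, then we can add ties of the $H_i$, all at least $10R$ apart, so that the resulting graphs satisfy (c), and satisfy \eqref{eq:ties} for $C_D\le b\le b_1$.

\smallskip\noindent\textit{Proof: }
Let two ties conflict if they are within $10b_1+100R$ of each other. Let $t$ be twice an upper bound on the number of conflicts of a tie, and put $\kappa=10tK(K+1)$. Partition $B_i$ into connected blocks of bounded size, each with more than $\kappa$ branch vertices. The blocks and the ties between different blocks form a graph of minimum degree at least $\kappa+2$, which is simple because the girth is large. If fewer than $\kappa$ blocks separated it, then both sides would contain a cycle. This would give a cut of $H_i$ with a bounded number of edges and at least $k$ vertices on each side, which is impossible for suitable~$K'$. So Lemma~\ref{lem:base} gives conflict-free ties which form, for each $i$, a $K$-connected graph on the blocks. Make the ties within $10R$ of these unavailable, forbid pairs of ties within $10R$ of each other, and apply Lemma~\ref{lem:ties} to the disjoint union of the $H_i$, with $p$ depending only on~$D$. After deleting fewer than $K$ edges, the undamaged blocks of $B_i$ still lie in one component, which gives~(c).

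\medskip
The difficulty is that one network might cut another in two. To prevent this we first set aside a highly connected subgraph. Apply Lemma~\ref{lem:bush} with parameter $D_1=(10D^{20})^8$, and apply the Claim to its $B_1$ with $H_1=G$. Call the result~$N$. Since ties follow shortest paths to $B_1$, the graph $N$ is $D_1/2$-convex, and it has no path of three branch vertices.

Apply Lemma~\ref{lem:bush} with parameter $D^{20}$ and $Y_0=N$, prescribing continuations that lead to~$N$. This gives~$P$. By $(*)$ and Lemma~\ref{lem:bush}(c), every directed edge more than $D$ from $P$ that points away from $P$ has a continuation of length at most $D^{1300}$ that leads to $N$ and stays more than $D$ from~$P$. Prescribe these, and apply Lemma~\ref{lem:bush} with parameter $D$ and $Y_0=N\cup P$ to obtain $B_1,B_2,B_3$. In this last application all but a fraction $o(1)$ of the heads from any edge have a prescribed continuation.

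Let $Y_1=P\cup B_1\cup B_2\cup B_3$. Form $H_i$ from $G$ by deleting each vertex outside $B_i$ that is within $D/3$ of~$Y_1$, unless its nearest vertex in $Y_1$ lies in $B_i$, more than $D/3$ from the branch vertices. Then $N\subseteq H_i$. Start along an edge pointing away from $Y_1$, after moving along $B_i$ if necessary. By $(*)$ and Lemma~\ref{lem:bush}, every vertex of $H_i$ is joined in $H_i$ to $B_i$ by a path of length at most $R$, and to $N$ by one of length at most $D^{1400}$. Hence property (c) for $N$, with a large enough constant, gives the hypothesis of the Claim for~$H_i$. The Claim yields $X_1,X_2,X_3$ satisfying (b) and~(c), and (a) follows from the definition of~$H_i$.

For (d), let $T^+\subseteq V(H_i)$ be as in \eqref{eq:ties}, let $T_1=T^+\cap V(N)$, and let $U=T_1^+$, formed in~$G$. Applying \eqref{eq:ties} to $X_i$ with $b$ and to $N$ with $b'$ gives
\[
 \delta_G(U)\le C_D|T|/\sqrt{b'}+b'^2\,\delta_{H_i}(T^+),\qquad
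 \delta_{H_i}(T^+)\le(1/\sqrt b+b^2\eps^*)|T|.
\]
A vertex of $X_i$ that is more than $D^{1500}$ from the edges of the three cuts defined by $T$, $T^+$ and $U$ lies in $T$ exactly if it lies in~$U$. We correct $U$ at the other vertices of~$X_i$. Choosing $b'$, then $b$, then $\eps^*$ in terms of $D$ and $\eps$ gives~(d). The bounds $b_1$ are chosen to cover all $\eps\ge\eps_0$.
\end{proof}

\section{Solving frames}\label{sect:solve}

A \emph{state} of a frame is a set $F$ of edges of the subdivided graph $W$ with degree~1 at each pin and degree 0 or~2 at each junction. From now on each component of $W$ has an even number of pins, which is equivalent to the existence of a state. The frame is \emph{solvable} if some state forms no cycle with the strands.

Let $W'\subseteq W$ have minimum degree at least~2 and a branch vertex in each component; it may be empty. Let $F$ be a state such that every cycle formed by $F$ and the strands uses an edge of~$W'$. Fixing $F$ outside $W'$ turns $W'$ into a frame, to which we say that $W$ \emph{reduces}. Its junctions are the branch vertices of~$W'$. Its pins are the old pins in $W'$ and the vertices at which an edge of $F$ leaves~$W'$. Its strands are the paths between these pins that $F$ and the old strands form outside~$W'$. It has a state, and if it is solvable then so is~$W$.

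A \emph{passage} is a path in $W$ between two pins with no inner pin. Let $\KK(a,b)$ be $1/2$ if a passage joins the pins $a,b$ within a thread, $1/4$ if one joins them through a junction, and 0 otherwise. Then $\KK$ is symmetric and stochastic. Let $\ST$ be the partial permutation matrix of the strands. Throughout this section $s$ is large and each thread has at most $2^s$ pins.

\begin{lemma}\label{lem:gap}
Let $\Pi$ be a set of pins, and let $\Pi_0$ be the set of junctions whose three threads have all their pins in~$\Pi$. If $\delta_W(T)\ge2^{-s}|T|$ for all $T\subseteq\Pi_0$, then $\|\KK f\|\le(1-2^{-7s})\|f\|$ for every $f\ge0$ supported on~$\Pi$.
\end{lemma}

\begin{proof}
Let $m$ passages leave a set $\Pi'\subseteq\Pi$. At most $2m$ junctions outside $\Pi'_0$ have a thread that meets~$\Pi'$. So $\delta_W(\Pi_0')\le6m$ and $|\Pi'|\le2^{2s+5}m$. By Cheeger's inequality, the sum of $(f(a)-f(b))^2$ over all passages $ab$ is at least $c2^{-4s}\|f\|^2$. The three passages through a junction form a triangle, so the ends of each passage are joined by a walk with an even number of passages, at most $2^{s+2}$, along their own thread and around such a triangle. Therefore the same sum is at most $C2^{2s}\sum_{a,b}\KK^2(a,b)(f(a)-f(b))^2=2C2^{2s}(\|f\|^2-\|\KK f\|^2)$.
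\end{proof}

Let $Z$ be a set of junctions such that every directed thread begins a path in $W$ of length at most $r$ ending in~$Z$, and let the girth exceed~$10r$. A \emph{$Z$-state} satisfies the conditions for a state except possibly at~$Z$. To generate a uniformly random one, take a spanning forest of $W$ whose trees have depth at most $r$ and are rooted at the vertices of~$Z$. Choose one of the two alternating patterns independently on each other thread. The parity conditions then determine the patterns on the trees. We need two facts.
\begin{itemize}\itemsep=0pt
\item[(Z1)] Given passages that avoid $Z$ and are more than $r+2$ apart in $W$, the probability that all lie in the random $Z$-state is the product of their entries in~$\KK$.
\item[(Z2)] If a subgraph $Y$ contains $Z$ and has one component in each component of $W$, then any $Z$-state can be changed on $Y$ to give a state.
\end{itemize}
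For (Z1), note that exchanging the patterns along a path with both ends in $Z$ preserves the distribution. Such paths, chosen within distance $r+2$ of one passage, permute the two patterns on its thread, or the four patterns at its junction, and do not affect the other passages. For (Z2), note that each component has an even number of junctions of odd degree, and join them in pairs in~$Y$.

The next lemma disposes of a part of the frame from which it is easy to escape.

\begin{lemma}\label{lem:freeze}
Let $W$ have girth at least $g\ge s^{40}$, and let $A\subseteq W$ be empty or of minimum degree at least~$2$. Suppose that
\begin{itemize}\itemsep=0pt
\item[(i)] $\delta_W(T)\ge2^{-s}|T|$ for every set $T$ of junctions that lie neither in $A$ nor on a marked thread;
\item[(ii)] each cut of a component of $W$ with at least $2^{g/s^{16}}$ junctions on each side has at least $2^{s^{17}}$ edges.
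\end{itemize}
Then there is a state $F$ such that every cycle formed by $A$, $F$ and the strands enters threads of $A$ at least $g/s^4$ times.
\end{lemma}

\begin{proof}
Let $B$ be the graph $B_1$ from Lemma~\ref{lem:bush} with $D=s^2$, so $R=s^{14}$. Its components have at least $2^{g/s^{16}}$ junctions, and a tie is within distance $D$ of at most $2^{s^{15}}$ others. By (ii) and Lemma~\ref{lem:base}, there are ties more than $D$ apart that connect $B$ within each component of~$W$. Their union $B'$ is $D$-convex. Let $Y=B\cup B'$, let $Z$ be its set of junctions, and take a random $Z$-state~$F$. We will later change it on $Y$ by~(Z2), so we must allow for any behaviour there.

\step{Routes.}
A \emph{move} is a path in $W$ between distinct pins. We use three kinds of moves, with weights.
\begin{itemize}\itemsep=0pt
\item A passage $ab$ with no edge in $A$ is \emph{free} if it is disjoint from~$Y$. It has weight $\KK(a,b)$ if it is free, and $4\KK(a,b)\ge1$ otherwise.
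\item An \emph{$A$-move} lies in $A$ except possibly for its first and last edge. If it enters $j\ge1$ threads of $A$, it has weight $2^{-js^2}$.
\item A \emph{jump} is any move of length at most~$2R$. It has weight~1.
\end{itemize}
A \emph{route} is a closed walk in which distinct strands alternate with moves, such that there is at most one jump, the $A$-moves enter threads of $A$ fewer than $g/s^4$ times in total, and the free passages are more than $R+2$ apart in~$W$. Its length is at least~$g$. Its weight is the product of the weights of its moves. It \emph{occurs} if its free passages lie in~$F$. By (Z1), this has probability at most $2^{g/s^2}$ times its weight.

It suffices that no route occurs. Indeed, a cycle violating the conclusion contains a strand, and it consists of strands, passages and $A$-moves. If it is not a route, choose two free passages within $R+2$ in $W$ with the fewest moves between them. The part strictly between them, closed by a jump, is a route that occurs.

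\step{The weight of all routes.}
Let $\gamma=2^{-7s}$ and $\theta=2^{-8s}$, and multiply the weight of each move by~$e^\theta$. We first show that the matrix of total weights of walks in which strands alternate with moves other than jumps has norm at most~$2^{20s}$.

If such a walk has $a$ passages meeting $B$ and $a'$ meeting $B'$, the extra factor is at most $4^{a+a'}\le16^a+16^{a'}$. So we may treat $B$ and $B'$ separately, with factor~16, and we consider~$B$. Let $\UU=\KK'\ST$, where $\KK'$ is $\KK$ restricted to the pins outside~$A$. As $\ST f$ vanishes on marks, (i) and Lemma~\ref{lem:gap} give $\|\UU\|\le1-\gamma$. Let $\mathbf I$ be the projection onto the ends of the passages meeting $B$, and let $m=D/10$. By convexity, $\mathbf I\UU^t\mathbf I=0$ for $1\le t\le m$, and the columns of $\UU^m\mathbf I$ have disjoint supports. Their entries are at most $2^{-m}$ and their sums at most~1, so $\|\UU^m\mathbf I\|\le2^{-m/2}$. The matrix $\mathbf A$ of $A$-moves has row and column sums at most $2^{-s^2/2}$.

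Now expand the powers of $e^\theta(\UU+16\,\mathbf I\UU+\mathbf A\ST)$. The powers of $e^\theta\UU$ have norms summing to at most $2/\gamma$. Any two consecutive factors of type $\mathbf I$ or $\mathbf A$ gain a further factor $2^{-s^2/30}$. So the total norm is at most
\[
 \sum_{j\ge0}(100/\gamma)^{j+1}\,2^{-\lfloor j/2\rfloor s^2/30}\le2^{15s},
\]
as required.

Next consider such walks that start with a fixed strand, have length at least $g/3$, and could be part of a route. Cut each at the first strand after length $g/8$. The initial parts are shorter than $g/4$, so they end at distinct pins. Square their weights and multiply by $2^{\text{length}/4}$. The passages from a pin then contribute at most $3/4$ in total, apart from a factor 16 that arises at most twice in any $m$ consecutive passages. The $A$-moves from a pin contribute at most $2^{-s^2}$. So the resulting sum is bounded, and the vector of weights of the initial parts has norm at most $C2^{-g/64}$.

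A route through a fixed strand splits at that strand and at its jump, if any, into at most two such walks, one of length at least~$g/3$. The matrix of jumps has norm at most $2^{3R}$. Give each route $w=\theta\cdot(\text{number of moves})$. Then the routes through a fixed strand have total $x$ at most
\[
 C\,2^{g/s^2}\,2^{-g/64}\,2^{40s}\,2^{3R}\le2^{-g/100}.
\]
Two routes are related only if they have free passages within $5R$ in~$W$, and at most $2^{6R}$ pins are that close to a given passage. So Lemma~\ref{lem:lll} applies.
\end{proof}

Let $\phi_\sigma(t)=t(2+\log t)^{-\sigma}$. A frame is \emph{$\sigma$-good} if each component with $n$ junctions has at least $\phi_\sigma(n)$ marked threads, and each cut of a component whose smaller side has $t$ junctions has at least $\phi_\sigma(t)$ edges. Since $\phi_\sigma$ is increasing wherever it exceeds~1, the last bound holds whenever both sides have at least $t$ junctions.

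We now increase the girth. In the next lemma it is essential that the loss in $\sigma$ depends on the factor by which the girth increases, and not on the girth itself.

\begin{lemma}\label{lem:amplify}
Let $W$ be a $\sigma$-good frame of girth at least $g$, with at most $2^s$ pins per thread, in which every set $T$ of at most $2^h$ junctions has $\delta_W(T)\ge2^{-s}|T|$. Let $y\ge1$, and suppose that $g\ge s^{40}$ and $s^{15}\max(yg,\sigma)\le h\le2^s$. Then $W$ reduces to a frame that has the properties in the first sentence with the parameters
\[
 s'=s^5,\qquad g'=yg,\qquad \sigma'=5\sigma+ys^{14},\qquad h'=h/s^7 .
\]
\end{lemma}

\begin{proof}
Put
\[
 \tau=2^{9s},\quad \alpha=2^{-s^2},\quad a=s^3,\quad L=2^{s^4},\quad r=5s^4,\quad J=g/s^7,\quad h_0=h/s^6 .
\]
By Lemmas~\ref{lem:heat} and~\ref{lem:gap}, the entries of $(\KK\ST)^t$ are at most $2^{-h/3}$ for $t\ge\tau/10$. The same holds for the lazy walk on~$W$. Lift that walk to the cubic tree and let $t=\tau/10$. At some time between $t$ and $100t$ it is at distance exactly $t$ from its start with probability at least $1/(200t)$, and it is then uniform on that sphere. Hence the non-backtracking random walk on $W$ has transition probabilities at most $2^{-h/4}$ after $\tau/10$ or more steps.

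\step{Step 1: the random choices.}
Take a maximal set of junctions more than $s^4$ apart in~$W$. Its cells have radius at most $s^4$ and at least $2^{s^4/2-1}$ junctions. Choose a uniformly random \emph{sink} in each cell, let $Z$ be the set of sinks, and generate a random $Z$-state $F$ with the cells as the forest. Independently, make each non-backtracking walk of $L$ threads in $W$ a \emph{wire} with probability $\alpha2^{-L}/L$.

The \emph{zone} of a sink consists of all paths of at most $a+2$ threads from it. The zone of a wire consists of the wire, the third thread at each inner junction, and all continuations by at most $a+2$ threads at both ends. We regard a zone as a tree mapped into~$W$, and call the image of a path in this tree a \emph{visit}.

A given non-backtracking walk in $W$ of length $t$ is a visit to possible zones of total probability at most $C\alpha2^{-t}$; we call this its \emph{weight}. Indeed, at most $CL2^{L-t}$ possible wires contain it apart from its first and last thread. At most $C2^{3a+L-t}$ others have it as a visit that uses a continuation. It is a visit to a sink only if $t\le2a+5$, and then for at most $2^{a+4}$ possible sinks.

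A \emph{run} is a path in which strands alternate with at most $2^a$ passages, beginning and ending with a strand. Its weight is the product of the entries of $\KK$ for its passages. A \emph{jump} is a path in $W$ of length at most $s^5$, with weight~1. In this proof a \emph{route} is a closed non-backtracking walk that repeats no strand, cut into \emph{pieces}: at most $h_0$ visits to specified distinct zones, at most $J+1$ jumps, and runs, each of which is followed by a visit or jump. We require that the passages of its runs are more than $r+2$ apart in~$W$. We exclude the following events.
\begin{itemize}\itemsep=0pt
\item[(1)] For a given route, its zones are chosen, and the passages of its runs avoid $Z$ and lie in~$F$.
\item[(2)] For a given directed thread $e$, no wire uses the last thread of any path of $a$ threads beginning with~$e$.
\item[(3)] For a given run with exactly $2^a$ passages, more than $r+2$ apart in $W$, these passages avoid $Z$ and lie in $F$, and no wire uses a thread containing one of their pins.
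\end{itemize}
By (Z1), an event (1) has probability at most the weight of the route, that is, the product of the weights of its pieces. Here we have summed over the possible zones.

\step{Claim 1: } The routes that meet a given thread have total weight at most $2^{-g/10}$.

\smallskip\noindent\textit{Proof: }
Cut the route open at a vertex $v$ of the thread. Cutting a piece in two costs a factor of at most $C/\alpha$. The matrices of weights of runs and visits have row and column sums at most $2^{2s^4}$, and that of jumps has sums at most $2^{2s^5}$. The matrix of runs and visits of length at least $\tau/2$ has entries at most $2^{2s^4-h/4}$. So the routes having a piece of length at least $\tau$ have total weight at most $2^{-h/4+C(h_0s^4+Js^5)}\le2^{-h/5}$.

Suppose that all pieces are shorter than~$\tau$. The visits from a given vertex, each with an optional run after it, have total weight at most $C\alpha2^s\tau^2\le2^{-s^2/2}$. So the walks ending at $v$ that consist of such pieces, with at most $J+2$ jumps, have total weight at most $2^{g/100}$. The route begins with a path of length $g/3$, which is determined by its last vertex. Outside the jumps, the weight of this path has a factor $1/2$ for each unit of length, and a further factor $C\alpha$ for each visit. There are at most $2^{5s}$ ways to place a visit or a jump on it. So its weight, summed over all ways of cutting it into pieces, is at most $2^{-g/4}$. Multiplying the two bounds proves the claim.

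\medskip
Consider a set $\Theta$ of between $2^{a-1}$ and $2^{a+1}$ threads. Weight each possible wire by its probability, and count how often it uses~$\Theta$. The first moment is at least $c\alpha|\Theta|$, and the second is at most $C\alpha|\Theta|(\tau+L|\Theta|2^{-h/4})$. By Cauchy--Schwarz, the possible wires that use $\Theta$ have total probability at least $c\alpha|\Theta|/\tau\ge2^{a/2}$. So the events (2) and (3) involving a given thread have total probability at most $2^{2a}\exp(-2^{a/2})$.

Give all events $w=1$. Each involves at most $2^{s^5}$ threads, counting those of its wires. Two events are related through $F$ or the sinks only if their walks come within $10r$ in~$W$. They are related through a wire only if one requires it and the other forbids it. So it remains to bound the events (1) that require a wire through a given thread. Outside the visit, such a wire is distributed as a non-backtracking random walk. It leads from the given thread, in at most $L$ steps, to within $a+2$ of the route. By Claim~1, these events have total probability at most $CL2^{a}2^{-g/10}$. Thus Lemma~\ref{lem:lll} applies, and we fix an outcome in which no event occurs.

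\step{Step 2: a subgraph of very large girth.}
Form $W_0$ from the wires as follows. Along each thread at a sink, and along both continuing threads at each end of a wire, add a path of at most $a$ threads to a wire. These paths exist by~(2). Then $W_0$ has minimum degree at least~2, and the sinks and the ends of wires are branch vertices. Each unbranched path of $W_0$, with the threads adjacent to it, lies in one zone.

\step{Claim 2: } Let $W_1$ arise from $W_0$ by adding at most $J$ paths in $W$ of length at most~$3a$. If a cycle formed by $W_1$, $F$ and the strands has its part in $W_1$ cut into subpaths of added paths and of unbranched paths of $W_0$, then there are more than $h_0$ of the latter.

\smallskip\noindent\textit{Proof: }
Suppose not. The strands and the passages disjoint from $W_1$ form runs. None has $2^a$ passages, as otherwise either an event (3) occurs or a part of it is closed by a jump to give an event~(1). If nothing else is left, we declare one passage to be a jump. The rest of the cycle consists of at most $h_0$ visits, and of jumps, each inside the tree formed by an added path and its adjacent threads.

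If two pieces belong to the same zone or added path, we split the closed walk there into two closed walks with fewer pieces, using paths in that tree. We keep one that contains a strand or, if there is no strand, one that is not null-homotopic. Repeating this and deleting backtracks, we obtain a closed walk with distinct zones and at most $J$ jumps. No strand is cancelled, since none is repeated. If two passages of its runs are within $r+2$ in $W$, we close a shortest part between two such passages by one more jump. The result is a route whose event occurs, a contradiction.

\medskip
In particular, the cubic graph obtained from $W_0$ by suppressing its vertices of degree~2 has girth more than~$h_0$. So its components have at least $2^{h_0/3}$ vertices.

\step{Step 3: restoring the cuts.}
Let $\Gamma$ be the intersection graph of the following paths: the maximal unbranched paths of $W_0$, the maximal paths formed by $F$ and the strands outside $W_0$, and all paths of at most $3a$ threads in~$W$. Its degrees are at most~$L^2$.

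Let two ties of $W_0$ conflict if they are within $2g'$ in~$\Gamma$. A tie has at most $2^{g's^5}$ conflicts, while a cut of a component of $W$ between components of $W_0$ has at least $\phi_\sigma(2^{h_0/3})\ge2^{h_0/4}$ edges. By Lemma~\ref{lem:base}, conflict-free ties connect $W_0$ within each component of~$W$. Call the result~$Y$.

Apply Lemma~\ref{lem:ties} to $Y\subseteq W$ with $p=2^{-ys^{13}}$. Forbid each set of $J$ ties that lies in a connected set of at most $2g'$ vertices of~$\Gamma$. A tie lies in at most $2^{g's^5}$ such sets, and $2^{g's^5}p^J\le p/1000$. Every thread lies on a tie, and each component has at least $2^{h/2}$ marked threads. So we may also require that, in each component, a fraction $p/2$ of the ties containing a marked thread is added. Let $W'$ be the result, and change $F$ on $W'$ into a state by~(Z2).

By Claim~2, $W$ reduces to~$W'$. A cycle of length less than $g'$ in the new frame is covered by a connected set of at most $2g'$ vertices of~$\Gamma$. This set contains at most $J$ added ties, contrary to Claim~2. So the new girth is at least~$g'$. The new threads have at most $2^{s'}$ pins.

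The old junctions in $W'$ can be partitioned into sets of size at most $L^2$, connected in $W'$, each containing one branch vertex of~$W_0$. So a set of $t$ new junctions that $\delta'$ new threads leave contains at least $t/L^2-\delta'$ branch vertices of~$W_0$. If $t\le2^{h'}$, these span a graph of average degree less than $5/2$ in the cubic graph of $W_0$, by the Moore bound for irregular graphs~\cite{AHL}. Hence $\delta'\ge t/(3L^2)\ge2^{-s'}t$.

Now let the set be the smaller side of a cut of a component, and let $\lambda=2+\log t$. We may assume that $\delta'<t/(2L^2)$. Extend the set along the threads to a set $T$ of at most $3L^2t$ old junctions with $\delta_{W'}(T)=\delta'$. Both sides of the cut of $W$ given by $T^+$ have at least $t/(2L^2)$ junctions, so it has at least $t/(2L^2\lambda^\sigma)$ edges. By \eqref{eq:ties} with $b=\max(p^{-10},(12L^4\lambda^\sigma)^2)$,
\[
 \delta'\ge\frac{t}{4L^2\lambda^\sigma b^2}\ge\phi_{\sigma'}(t).
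\]
Finally, a component with $n$ junctions gives one with $n'$ junctions, where $\sqrt n\le n'\le n$, and with at least $p^2\phi_\sigma(n)\ge\phi_{\sigma'}(n')$ marked threads.
\end{proof}

\begin{lemma}\label{lem:solve}
If $\sigma$ is large, then every $\sigma$-good frame with at most $2^\sigma$ pins per thread and girth at least $\sigma^{1000}$ is solvable.
\end{lemma}

\begin{proof}
Let $s=\sigma^3$, and let $A$ be the union of the components with more than $2^{2^\sigma}$ junctions. In any other component, with $n$ junctions, a set $T$ that avoids the marked threads misses at least $\phi_\sigma(n)/3$ junctions. So $\delta(T)\ge|T|(2+2^\sigma)^{-2\sigma}/3\ge2^{-s}|T|$. Thus Lemma~\ref{lem:freeze} applies with $g=\sigma^{1000}$, and $W$ reduces to a $\sigma$-good frame on $A$ of girth at least~$\sigma^{988}$.

This frame satisfies the hypothesis of Lemma~\ref{lem:amplify} with $h=2^\sigma-1$. Let $s_i=s^{5^i}$ and $y=s_{2000}^{40}$, and apply that lemma 2000 times with this~$y$. After $i\ge1$ applications the girth bound is at least $y^i\ge s_i^{40}$. The other inequalities persist because $h$ remains exponential in $\sigma$, while all the other parameters are bounded by a fixed power of~$\sigma$. The result is $y^2$-good, has at most $2^{y^2}$ pins per thread, and has girth at least $(y^2)^{1000}$.

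So we can repeat the argument with $y^2$ in place of~$\sigma$. The components never grow, so eventually $A$ is empty.
\end{proof}

\section{Switches and the proof of the main theorem}\label{sect:proof}

Take a cycle, ignore one of its vertices if its length is odd, and call the others $u_1,\dots,u_{2q}$ in cyclic order. For $1\le j\le q-2$, join $u_j$ to $u_{2q-2-j}$, using disjoint paths outside the cycle. We call the result a \emph{switch}, and the edges leaving it at $u_{q-1}$, $u_{2q-2}$, $u_{2q-1}$ and $u_{2q}$ its \emph{ports}. There are two ways of taking alternate arcs $u_ju_{j+1}$ of the cycle. In both, the arcs and the added paths form two paths, one of which spirals out from $u_{q-1}$ through all the added paths. In one case it ends at $u_{2q-2}$, and in the other at~$u_{2q}$. So the switch has two \emph{positions}, which pair its ports differently and cover all its vertices except possibly the ignored one. Switching gadgets in graphs of large girth are also used in~\cite{DMMPS}.

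A \emph{hub} consists of five disjoint switches in a row, with consecutive ones joined by a path between two ports. It has twelve remaining ports.

Fix a large $D$, let $L=D^{200}$, and let $G,P,X_1,X_2,X_3$ be as in Lemma~\ref{lem:networks}. The \emph{cubic graph} of $P$ or $X_i$ is obtained by suppressing its vertices of degree~2.

\begin{lemma}\label{lem:hub}
There is an $\eta>0$, depending only on $D$, such that the following holds if $\eps_0$ is small in terms of $D$ and $k$ is large. Every non-empty $U\subseteq V(G)$ with $\delta_G(U)\le\eta|U|$ contains a hub with at most $(\log|U|)^8$ vertices, together with all vertices within distance $L$ of it. The five cycles of the hub lie in $P$, at least $L$ apart, and the rest of it consists of links from these cycles to $X_2$ and of paths in~$X_2$.
\end{lemma}

\begin{proof}
Let $U^\circ$ be the set of vertices whose ball of radius $2L$ lies in~$U$. If $\eta$ is small, then $U^\circ$ contains at least $|U|/C_D$ branch vertices of each of $P$ and $X_2$, and at most $C_D\eta|U|$ edges of the respective cubic graph leave this set of branch vertices. Lemma~\ref{lem:extract}, applied in the cubic graph of $X_2$ with a small constant depending on $D$, therefore gives a subgraph $Q\subseteq X_2$ near~$U^\circ$. By Lemma~\ref{lem:networks}(d) there is a set $U_1$ with $U_1\cap V(X_2)=V(Q)$ and $\delta_G(U_1)/|U_1|$ as small as we wish in terms of~$D$. Let $n=|V(Q)|$, so that $k\le n\le|U_1|\le C_Dn$.

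In the same way we find $P'\subseteq P$ near $U_1^\circ$, of minimum degree at least~2, in which every path of $\lambda=10D^{140}$ edges has an inner branch vertex. Call a walk \emph{straight} if the ends of each of its subwalks, with $j$ edges say, are at distance at least $j/(10\lambda)$ in~$G$. Straight walks are paths.

\step{Claim: } $P'$ has a cycle contained in the union of two straight paths of length at most $C_D\log n$.

\smallskip\noindent\textit{Proof: }
Otherwise such straight paths are determined by their ends. Start at a vertex, and repeatedly extend each straight path in two non-backtracking ways by $\lambda$ edges. Let $n_i$ be the number of straight paths after $i$ steps. If an extension at step $i+1$ is not straight, then a violating subwalk starts in the part added at step $i-j+1$, for some $j\ge k/(3\lambda)$. The part added in steps $i-j+1$ to $i$ is straight, and its ends are within $(j+1)/10+2\lambda$ of each other. Hence
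\[
 n_{i+1}\ge2n_i-\sum_{j\ge k/(3\lambda)}2^{j/10+3\lambda}\,n_{i-j}.
\]
By induction $n_{i+1}\ge\frac32n_i$, which contradicts $n_i\le|V(P')|$ for some $i\le C_D\log n$.

\medskip
Deleting from $U_1$ the vertices within $L$ of this cycle hardly changes $\delta_G(U_1)/|U_1|$. So we can find five such cycles, at least $L$ apart. Their union with the $X_i$ is $D/6$-convex. From each cycle vertex that needs a path we take a link to $X_2$; it ends at a \emph{terminal} in~$Q$. Two links start more than $D^{20}$ apart unless their starts are joined by a short arc of one cycle, in which case they lie in different branches of a tree. So the links are disjoint, and the terminals are at least $D^{20}/2$ apart in~$Q$. By straightness, at most $D^{150}t$ terminals are within distance $t$ of a given one.

It remains to join the terminals in the required pairs. As in~\cite{BFU} we use random walks. Let $p_t$ be the largest $t$-step transition probability of the lazy walk on~$Q$. A set $T$ that induces a forest in $Q$ has $\delta_Q(T)\ge|T|/(30R)$, so $p_t\le(1-D^{-15})^t$ for $t\le k/3$. For $t\ge k/3$, Lemma~\ref{lem:heat} with $V=\min(2^{t^{1/10}},n/2)$ gives $p_t\le2^{-t^{1/10}/3}+2n^{-1/3}$. After $t_0=(\log n)^6$ steps, all transition probabilities lie between $1/(2n)$ and $2/n$.

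For each pair choose independently a lazy walk of length $2t_0$ conditioned to join the two terminals. Each half has density at most~4 with respect to the unconditioned walk from its terminal. So the expected number of other walks that meet a given one is at most
\[
 C\sum_{t=D^{20}/2}^{2t_0}D^{150}\,t\,(t+1)\,p_t<1/100 .
\]
By Lemma~\ref{lem:lll}, the walks can be chosen disjoint. We take a path in each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $D$ large in terms of~$\eps$. The constants $\eta$, $\eps_0$, $\eps_1$, $s$ and $\sigma$ below depend only on~$D$. We put $K=2^{s^{17}}$ and choose $k$ last.

\step{Step 1: placing the hubs.}
Let $\eps_1$ be small. In the cubic graph of $X_1$, take a maximal family of disjoint sets that satisfy the conclusion of Lemma~\ref{lem:extract} for~$\eps_1$. Call the corresponding subgraphs of $X_1$ \emph{cores}, and let $A$ be their union. There is at least one core, and
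\begin{equation}\label{eq:outside}
 \delta(T)\ge\eps_1|T|/2
\end{equation}
in this cubic graph for every set $T$ of its vertices outside~$A$.

For a core with $m$ vertices, Lemma~\ref{lem:networks}(d) gives a set $U$ that meets $X_1$ exactly in the core, with $\delta_G(U)\le\eta m/2$ and hence $|U|\le C_Dm$. Apply Lemma~\ref{lem:hub} repeatedly, each time deleting from $U$ the vertices within $L$ of the new hub. This gives at least $m/(\log m)^9$ hubs. Every vertex is within $R$ of $X_1$, so hubs of different cores are also at least $L/2$ apart. From each hub take one link to $X_1$, which ends in its core, and ten links to $X_3$, using different ports.

\step{Step 2: connecting the hubs.}
Contract each hub to a vertex, and consider the graph formed by $X_3$ and the links to it. Suppose that a cut with at most nine edges separates two hubs. By Lemma~\ref{lem:networks}(c), one side meets $X_3$ in a forest. Take a hub on this side. If $j$ of its links end in the forest, then at least $j$ edges of $X_3$ leave the forest, because these ends are far more than $3R$ apart in~$X_3$. Each of its other $10-j$ links also contains an edge of the cut, a contradiction.

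So Lemma~\ref{lem:ww} gives paths that connect all the hubs. They are vertex-disjoint in $G$, since $G$ is cubic. Let $\Sigma$ consist of the hubs, these paths, and the links to $X_1$ without their last vertices. The union of $\Sigma$ and $X_1$, with the edges between them, is $D/20$-convex.

\step{Step 3: turning the rest of $G$ into a frame.}
Call the following edges \emph{forced}:
\begin{itemize}\itemsep=0pt
\item each edge leaving $X_1$, and each unused port;
\item for each vertex $z$ outside $\Sigma\cup X_1$ that is joined to $\Sigma$ by an edge that is not a port, the other two edges at~$z$;
\item each edge of a fixed perfect matching of $G$ that is disjoint from $\Sigma$, $X_1$ and the edges above.
\end{itemize}
Delete $\Sigma$, the vertices $z$ and the forced edges. The remaining graph contains $X_1$ and has degrees 2 and~3. Its vertices of degree~3 are the branch vertices of $X_1$ and some vertices within distance~3 of $\Sigma\cup X_1$ that have lost their matching edge. By convexity, no two of them are adjacent.

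Cut its long unbranched paths and cycles into segments of between $2^D$ and $2^{D+1}$ vertices. By convexity, at least half the vertices of a segment are more than $D/1000$ from $\Sigma\cup X_1$. By Lemma~\ref{lem:base} we can choose such a vertex $v$ in each segment, all at least $D/100$ apart. For each of them take a path $vuu'u''$ with $vu$ and $u'u''$ forced, and force $uu'$ in place of these two edges. Now $v$ and $u''$ have degree~3, and all unbranched paths have length at most $2^{D+3}$. We obtain a frame $W_1$, apart from the parity condition. Its pins are the vertices of degree~2, its strands are the forced edges between pins and the forced paths through the vertices~$z$, and its marks are the pins whose forced edge leads to~$\Sigma$.

We must still attach all of $W_1$ to~$X_1$. Let $B$ be the graph $B_1$ given by Lemma~\ref{lem:bush} for $W_1$ with parameter~$D^{10}$. Partition $B$ into connected blocks of large size, bounded in terms of~$D$. In each block disjoint from $X_1$, use Lemma~\ref{lem:base} to choose a pin that in $G$ is more than $D/1000$ from $\Sigma\cup X_1$ and more than 5 from all junctions, so that the chosen pins are at least $2^{2D}$ apart. From each of them take a link to $X_1$ beginning with its forced edge, using $d=D/500$. By the convexity of $B$, this link moves away from~$B$.

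Unforce the edges of each link, force the edges that leave it at inner vertices, and unforce the old forced edges that meet these. Then, as long as two adjacent vertices of $W_1$ have no forced edge, force the edge between them. All changes lie within distance~3 of the links, and no edge of $B$ or $X_1$ is lost. Let $W$ be the new frame. Its junctions are independent in $G$, and its threads have at most $C_D$ pins.

From any vertex of $W$ we can move away from the nearest link, reach $B$ by Lemma~\ref{lem:bush}(b), and follow a block and its link to~$X_1$. So $W$ is connected, and each of its vertices is within distance $C_D$ of $X_1$ in~$W$. The marks correspond to the ports that are not joined to other ports, so their number is even. Thus $W$ has an even number of pins.

\step{Step 4: solving the frame.}
The junctions of $W$ can be partitioned into connected sets of size at most $C_D$, each containing one branch vertex of~$X_1$. So a set $T$ of junctions contains at least $|T|/C_D-\delta_W(T)$ such branch vertices. Hence \eqref{eq:outside} gives condition (i) of Lemma~\ref{lem:freeze} for some $s$ depending only on~$D$. In the same way Lemma~\ref{lem:networks}(c) gives condition~(ii), since the girth of $W$ is at least $k/C_D$.

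So $W$ reduces to a frame on the cores, of girth at least $k/C_D$. Its threads have at most $9R$ pins. By Lemma~\ref{lem:extract} and Step~1, it is $\sigma$-good for some large $\sigma$ depending only on~$D$. By Lemma~\ref{lem:solve} it is solvable, and therefore so is~$W$.

\step{Step 5: merging the cycles.}
Take a state that solves $W$, the forced edges, the paths of $\Sigma$ outside the switches, and a position of each switch. Together they form disjoint cycles of $G$, each of which passes through a switch. They miss only junctions of $W$ and ignored vertices of switches, and these form an independent set.

As in Kotzig's argument for Euler tours~\cite{Ko}, choose the positions so that the number of cycles is smallest. The paths of $\Sigma$ connect all the switches. So if there were two cycles, some switch would have its two paths on different cycles, and changing its position would merge them. Hence there is a single cycle, and it is dominating.

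Each missed vertex is within distance~3 of one of the vertices $v$ from Step~3, or of the union of $\Sigma$, $X_1$ and the links from Step~3. The vertices $v$ are $D/100$ apart. The union is $cD$-convex, and at least a third of its vertices have an edge leaving it, beyond which lie disjoint trees of $2^{cD}$ vertices each. So at most $2^{-cD}n\le\eps n$ vertices are missed.
\end{proof}

The proof needs the missed vertices because they allow every defect to be repaired by parity, as in~(Z2). A 2-factor of a bipartite graph must instead satisfy an equation over the integers on every cut, and connectivity of a sparse network is not enough to restore these equations. We do not know how to overcome this, and leave open whether the last $\eps n$ vertices can be included.

\end{document}
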